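# Meromorphic solutions and complete integrability: Kowalewski's principle in two degrees of freedom

Claude

*Autonomous unpublished manuscript*

### Introduction

Sophya Kowalewski found her top by asking when the solutions of the equations of motion are meromorphic functions of complex time [12]. The missing integral came afterwards. This paper proves that in two degrees of freedom such an integral always exists near a nondegenerate invariant torus. Our model is the system

(i) $$\dot{\mathbf m}=\mathbf m\times A\mathbf m+\mathbf h\times\mathbf a,\qquad \dot{\mathbf h}=\mathbf h\times A\mathbf m+k\,\mathbf m\times\mathbf a,\qquad A=\operatorname{diag}(c_1^{-1},c_2^{-1},c_3^{-1}),$$

which governs elastic rods in the space form of curvature $k$ and, for $k=0$, the heavy top. Jurdjevic [11] extended Kowalewski's integral and her method of integration to (i). He also listed the meromorphic cases, under restrictions on the $c_j$ and on the orders of the poles, and he stressed that meromorphy and complete integrability are different questions. We shall derive the second property from the first, without using the form of the equations or the orders of the poles.

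Let $V\subset\mathbb C^d$ be a smooth connected closed algebraic variety of dimension four, with an algebraic symplectic form $\omega$ and a polynomial Hamiltonian $H$, all defined over $\mathbb R$. Let $X$ be the Hamiltonian vector field. Examples are the polynomial Hamiltonians on $\mathbb C^4$, and those on the regular coadjoint orbits of $E_3$, $\mathrm{SO}_4$ and $\mathrm{SO}(1,3)$, which include (i). *Kowalewski's condition* is the following.

(K) *The solutions that start in some nonempty open subset of $V$ are meromorphic on the whole plane of complex time.*

By a *KAM torus* we mean a real analytic invariant two-torus in $V(\mathbb R)$ on which the flow is analytically conjugate to a linear flow with Diophantine frequency ratio, and which satisfies the twist condition recalled in Section 3.

MAIN THEOREM. *Suppose that* (K) *holds, and let $\mathcal T$ be a KAM torus. Then $X$ is completely integrable, with real analytic integrals, in a neighbourhood of $\mathcal T$. More precisely, there are a polydisc $D\subset\mathbb C^2$ about $0$, a holomorphic function $H_0$ on $D$, and a map $\Theta(\vartheta,J)$, $2\pi$-periodic in $\vartheta_1$ and $\vartheta_2$, such that:*

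(a) *for real arguments, $\Theta$ is an analytic symplectic diffeomorphism onto a neighbourhood of $\mathcal T=\{J=0\}$, and $H\circ\Theta=H_0(J)$;*

(b) *the components of $\Theta$ are meromorphic on $\mathbb C^2\times D$.*

The solutions near $\mathcal T$ are therefore

(ii) $$x(t)=\Theta\big(\vartheta+t\nabla H_0(J),\,J\big).$$

They are restrictions to straight lines of periodic meromorphic functions of two variables, as in Kowalewski's formulas. KAM tori have density one at an elliptic equilibrium with no resonance of order at most four and with nonzero twist [4], [17]. Under (K), the system is thus completely integrable on an open invariant set of density one at such a point. In the other direction, a single KAM torus without an analytic second integral nearby rules out (K).

The theorem is local in the actions. We do not prove that the new integral is algebraic, or that it extends over the whole phase space. The converse is false, as the Hamiltonian $p_1^2+q_1^6+p_2^2+q_2^6$ shows.

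The general results known to us run in the opposite direction. Kozlov [13], Ziglin [24], and Morales-Ruiz and Ramis [15] turn the branching of solutions into obstructions to integrals. Adler and van Moerbeke [1] show that algebraic integrability produces full families of Laurent solutions, and their criteria for algebraic integrability start from integrals already in hand. Audin [5] compares the two properties for the top and for the Hénon–Heiles system. To our knowledge, the passage from (K) to first integrals has been made only by classifying particular families.

The proof studies the resonances that accumulate on $\mathcal T$. Section 1 completes the flow to an action of $\mathbb C$. Section 2 shows that the real flow has no entropy, so that the separatrices of a broken resonance cannot split. Section 3 shows that such separatrices close up into rational curves. Section 4 shows that these curves sweep out algebraic surfaces, and deduces that no resonance near $\mathcal T$ is broken. Section 5 removes the small divisors and completes the proof.

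Several ideas are borrowed. The completion in Section 1 is that of Palais (see [7]). The bound of entropy by degree goes back to Gromov [8], and the use of a strip of analyticity to limit complexity appears in [16]. The uniformization argument in Section 3 adapts Ushiki's [22]. Section 5 follows the pattern of Rüssmann [19] and de la Llave [14], in which the vanishing of obstructions forces convergence.

Condition (K) is assumed from now on.

## 1. The manifold of solutions

We use the following theorem of Levi and Rothstein [18], [20]. *Let $U$ be a connected complex manifold, and let $F$ be holomorphic near $\{0\}\times U$ in $\mathbb C\times U$. If $F(\cdot,z)$ continues meromorphically to $\mathbb C$ for all $z$ in a nonempty open set, then $F$ continues meromorphically to $\mathbb C\times U$.*

It follows that the solution $x(t,z)$ with $x(0,z)=z$ is meromorphic on $\mathbb C\times V$. In particular every solution is meromorphic. Let $\widehat V$ be the set of all solutions, including those with a pole at $t=0$.

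LEMMA 1. *$\widehat V$ is a complex manifold containing $V$ as an open subset. The translations of time form a holomorphic action $\varphi_t$ of $\mathbb C$ on $\widehat V$, which extends the flow and preserves extensions of $\omega$ and $H$. If $c:S\to\widehat V$ is a holomorphic map, the coordinates of $\varphi_t c(\zeta)$ are meromorphic on $\mathbb C\times S$.*

*Proof.* Evaluation at time $s$ identifies the solutions that are finite at $s$ with $V$. Take these identifications as charts. If a solution is finite at $s$ and $s'$, join the two times by a path avoiding its poles. Nearby solutions continue along this path, and they are single-valued. Hence the transition maps are defined on open sets, are holomorphic, and preserve $\omega$ and $H$. Any two solutions lie in a common chart, so $\widehat V$ is Hausdorff.

For the last assertion, write locally $c(\zeta)=\varphi_s z(\zeta)$ with $z(\zeta)\in V$. The coordinates in question are those of $x(t+s,z(\zeta))$. ∎

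## 2. Rational extrapolation and entropy

We shall recover a long segment of an orbit from its initial point by a rational formula of small degree. In the next lemma $\|\cdot\|$ is the norm of the Hardy space $H^2$ of the unit disc.

LEMMA 2. *Let $\mathcal Q$ be an $\ell$-dimensional space of bounded holomorphic functions on the disc, containing the constants. Let $|w_0|<1$ and $N\ge1$. There is a function $\mathcal A=\mathcal A_1/\mathcal A_2$ on $\mathbb C^N$ with the following properties.*

(a) *$\mathcal A_1$ and $\mathcal A_2$ are polynomials of degree at most $2\ell$ in the real and imaginary parts of the variables, and $\mathcal A_2>0$.*

(b) *Suppose that $u=P/Q$ has Taylor series $\sum u_jw^j$ at $0$, where $P$ is holomorphic in the disc, $Q\in\mathcal Q$, $Q(w_0)=1$ and $|P|,|Q|\le B$. Then*
$$|\mathcal A(u_0,\dots,u_{N-1})-u(w_0)|\le 2B^2|w_0|^N(1-|w_0|)^{-1/2}.$$

*Proof.* For $S\in\mathcal Q$, let $TS$ be the Taylor polynomial of degree less than $N$ of $S\sum_{j<N}u_jw^j$. The operator $T$ is linear in the $u_j$. Let $S$ minimize $\|S\|^2+\|TS\|^2$ subject to $S(w_0)=1$, and put $\mathcal A=(TS)(w_0)$. If $e\in\mathcal Q$ represents evaluation at $w_0$, and $M$ is the adjugate of $1+T^*T$, then $S=Me/\langle Me,e\rangle$. This proves (a).

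In the situation of (b), comparison with $Q$ gives $\|S\|^2+\|TS\|^2\le2B^2$. The function $Q\cdot TS-PS$ vanishes to order $N$ at $0$, has norm at most $2B^2$, and equals $\mathcal A-u(w_0)$ at $w_0$. Divide it by $w^N$ and use the bound $|v(w_0)|\le\|v\|(1-|w_0|)^{-1/2}$. ∎

THEOREM 1. *The flow has zero topological entropy on every compact invariant set $\Lambda\subset V(\mathbb R)$.*

*Proof.* The solutions in $\Lambda$ are holomorphic in a common strip about the real axis. Fix $b\ge1$. For $z_0\in\Lambda$, choose a circle $|t|=R>2b$ such that $x$ is jointly holomorphic near its product with $\{z_0\}$. For $z$ near $z_0$, the function $x(\cdot,z)$ is uniformly bounded on this circle and has boundedly many poles inside it.

By compactness there is therefore an $m$ with the following property. For each $z\in\Lambda$ there is a polynomial $q_z$ of degree at most $m$, with $|q_z|\ge1$ on $\mathbb R$ and $|q_z(t)|\le m(1+|t|)^m$, such that $q_zx(\cdot,z)$ is holomorphic and bounded by $m$ for $|t|\le2b$.

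Consider the rectangle $-b<\operatorname{Re}t<n+b$, $|\operatorname{Im}t|<b$, and the polynomial
$$Q(t)=\prod_{j=0}^n q_{\varphi_jz}(t-j).$$
It has degree at most $m(n+1)$, and $|Q|\ge1$ on $\mathbb R$. Both $Q$ and $Qx(\cdot,z)$ are holomorphic in the rectangle and bounded there by $B=e^{Cn\log n}$.

Map the rectangle conformally onto the disc by $w$, with $w(0)=0$. The rectangle contains the disc of radius $b$ about each point of $[0,n]$, so its hyperbolic density there is at most $2/b$. Hence $1-|w(j)|\ge e^{-2n/b}$ for $0\le j\le n$.

Apply Lemma 2 to each coordinate of $x(\cdot,z)$. Take $w_0=w(j)$, $N=\lceil n^2e^{2n/b}\rceil$, the denominator $Q/Q(j)$, and for $\mathcal Q$ the polynomials in $t$ of degree at most $m(n+1)$. Since $X$ is polynomial, $u_i$ is a polynomial in $z$ of degree $O(i)$. Thus each coordinate of $\varphi_jz$ is approximated on $\Lambda$ by a real rational function of $z$ with positive denominator. The degree is $O(n^3e^{2n/b})$, and the error is at most $2B^2e^{n/b-n^2}$, which tends to $0$.

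Compare these functions with the multiples of $\epsilon$ in a fixed bounded interval. This gives $O(n/\epsilon)$ polynomials. By Warren's theorem [23], in the form that allows zero signs, $s$ polynomials of degree at most $\Delta$ on $\mathbb R^d$ have at most $(Cs\Delta)^d$ sign patterns. For large $n$, two points of $\Lambda$ with the same pattern stay within $2\epsilon$ of each other in every coordinate at the times $0,\dots,n$. The entropy is therefore at most $2d/b$, and $b$ is arbitrary. ∎

## 3. Broken resonances and rational curves

Let $\mathcal T$ be a KAM torus, and normalize $H=0$ on it. For any prescribed $m_0$, the Birkhoff normal form gives analytic symplectic coordinates $(\theta,s,I,I_2)$ near $\mathcal T=\{I=I_2=0\}$ in which $H$ is independent of the angles $\theta,s$ up to order $m_0$. Solve $H=E$ as $I_2=-K$ and take $s$ as time. On each energy level this gives the Hamiltonian

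(1) $$K=h(I,E)+f(\theta,s,I,E),\qquad f=O\big((|I|+|E|)^{m_0}\big).$$

The number $\alpha=h_I(0,0)$ is Diophantine. The *twist condition* is $h_{II}(0,0)\ne0$. Its sign plays no role, and we take it positive. We fix a large $m_0$, to be specified in Section 5.

Let $\Pi_E$ be the return map to $s=0$. By the KAM theorem [4], [17], there are numbers $\alpha_-<\alpha<\alpha_+$ and a compact interval $\mathcal E$ about $0$ with the following property. For $E\in\mathcal E$, the map $\Pi_E$ has analytic invariant graphs $\Gamma_{\alpha_-}(E)$, $\Gamma_\alpha(E)$, $\Gamma_{\alpha_+}(E)$, continuous in $E$, on which it is conjugate to the corresponding irrational rotations. On the annulus $A_E$ between the outer two graphs, $\Pi_E$ is an area preserving twist map. We need three facts about such maps; see [9] for the first two.

(T1) Essential invariant circles are Lipschitz graphs, with a uniform constant. They form a compact family on which the rotation number is continuous. At most one of them has a given irrational rotation number.

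(T2) Let $z_0$ lie on an invariant graph. A point vertically above (below) $z_0$ has all its forward iterates strictly to the right (left) of those of $z_0$. Infinitesimally, $\partial\theta_n/\partial I>0$ along the graph for $n\ge1$.

(T3) (Angenent [2].) If the topological entropy is zero, every number between the rotation numbers of the two boundary circles is the rotation number of an essential invariant circle.

By Theorem 1 and Abramov's formula, $\Pi_E$ has zero entropy. So for each reduced fraction $p/q\in(\alpha_-,\alpha_+)$ we may choose an invariant graph $\Gamma_{p/q}(E)$ with that rotation number. By (T1), these graphs tend to $\Gamma_\alpha(E)$ as $p/q\to\alpha$.

On the universal cover put $g_E=\Pi_E^q-(2\pi p,0)$, and write $g_E(\theta,I)=(\theta^*,I^*)$. Call the resonance $p/q$ *intact* at $E$ if some invariant graph consists of fixed points of $g_E$, and *broken* otherwise. Near a fixed point lying on an invariant graph, (T2) gives analytic functions $Y,W$ such that

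(2) $$\theta^*=\theta\iff I=Y(\theta,E),\qquad\text{and then}\quad I^*-I=W(\theta,E).$$

Part (b) of the next lemma is a simple case of an alternative studied in [3].

LEMMA 3. (a) *If $p/q$ is intact at $E$, its graph of fixed points contains every fixed point of $g_E$ in $A_E$.*

(b) *The set of $E\in\mathcal E$ at which $p/q$ is intact is either finite or all of $\mathcal E$.*

(c) *If $p/q$ is broken at $E$, then $\Gamma_{p/q}(E)$ contains an open arc whose points move monotonically under $g_E$ from one endpoint $z_-$ to the other $z_+$. Both endpoints are isolated fixed points with positive eigenvalues.*

*Proof.* Part (a) follows from (T2).

The set in (b) is closed by (T1). At an accumulation point, (2) holds along a whole limiting graph of fixed points. The function $W(\cdot,E)$ vanishes identically for a convergent sequence of energies, hence for all nearby energies. The accumulation points thus form an open and closed set.

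For (c), take a component of the complement of the fixed points in $\Gamma_{p/q}(E)$. Suppose that $z_+$ is not isolated. Then $W(\cdot,E)\equiv0$ near it. With $\eta=I-Y$, preservation of area gives $\eta^*=\eta+O(\eta^2)$, while $\theta^*-\theta$ is comparable to $\eta$. An orbit on the arc would have $\eta_j\to0$ with constant sign and $\sum|\eta_j|=\infty$. Its angles could not converge, a contradiction.

Finally, the limiting directions of an orbit on the arc lie in a proper convex cone, and $Dg_E(z_+)$ maps their set into itself. So $Dg_E(z_+)$ has a positive eigenvalue, and its determinant is one. The same arguments apply to $z_-$ and $g_E^{-1}$. ∎

Apply the Weierstrass preparation theorem to $W$. Outside a countable set of energies, each endpoint lies on an analytic family $z(E)$ of fixed points of constant multiplicity. Countably many such families suffice.

Consider one family. Let $\gamma_E$ be the corresponding periodic orbits and $T(E)$ their periods, and put $G=\varphi_{T(H)}$. This is the time-one map of a function of $H$, so it is symplectic. On each complex energy level in $\widehat V$ near the given one, it is a globally defined automorphism.

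Near a point of $\gamma_E$ choose symplectic coordinates $(t,E,\xi,\eta)$ with $H=E$, $X=\partial_t$ and $\gamma_E=\{\xi=\eta=0\}$. Writing $z=(\xi,\eta)$, we have

(3) $$G(t,E,z)=(t+\Delta(E,z),\,E,\,g_E(z)),\qquad \Delta(E,0)=0.$$

LEMMA 4. *Suppose that $z(E_0)$ is the endpoint $z_+$ of an arc as in Lemma 3. For $E$ near $E_0$ there are points $o_E\in\gamma_E$ and injective holomorphic immersions $\psi_E:\mathbb C\to\widehat V\cap\{H=E\}$, holomorphic in $E$ and real for real arguments, of one of two types:*

(h) *$\psi_E(0)=o_E$ and $G\psi_E(u)=\psi_E(\lambda_Eu)$, with $0<|\lambda_E|<1$;*

(p) *$G\psi_E(u)=\psi_E(u+1)$, and $\psi_E(u)\to o_E$ as $u\to\infty$ with $|\arg u|\le2\pi/3$.*

*The map $(u,t,E)\mapsto\varphi_t\psi_E(u)$ immerses a hypersurface whose characteristics are the $u$-curves. For real $E$, its real part contains the orbits through any such arc that reaches $z(E)$ from the same side.*

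*Proof.* We first construct a stable curve $z(u)$ of $g_E$. If the fixed point is hyperbolic, take its stable manifold with the linearizing parameter.

Otherwise the linear part is unipotent, and by (T2) it is not the identity. By the formal normal form [21], for any prescribed $n$ the coordinates can be chosen so that $G$ agrees, up to $O(|z|^n)$, with the time-one map of
$$\dot\xi=\eta,\quad\dot\eta=U_\xi,\quad\dot t=\pm U_E,\qquad U=c(E)\xi^m+O(\xi^{m+1}).$$
Here $c\ne0$, and $m-1\ge2$ is the multiplicity of the fixed point. Take $n$ much larger than $m$, and put $e=\eta^2/2-U$.

Let $z_j$ be an orbit on the arc. It is monotone on a Lipschitz graph, so $\sum_{i\ge j}|z_{i+1}-z_i|\le C|z_j|$. Also $|g_E(z)-z|\ge|z|^{m-1}/C$. Therefore

(4) $$|e(z_j)|\le C\sum_{i\ge j}|z_i|^n\le C|z_j|^{n-m+2}.$$

Change the signs of $\xi$ and $\eta$ if necessary. Then (4) shows that $c>0$ and that, for large $j$, $\xi_j>0$ and $\eta_j\sim-\sqrt{2U(\xi_j)}$. The sign is negative because $\eta_j$ increases to $0$.

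Near this branch, in the region $|e|<|\xi|^{m+1}$ and with $\xi$ on the Riemann surface of the logarithm, use as coordinates $e$ and the time
$$v=-\int^\xi(2U+2e)^{-1/2}\,d\xi\ \sim\ \mathrm{const}\cdot\xi^{1-m/2}.$$
They cover the set where $v\in S=\{|\arg(v-R)|<3\pi/4\}$ and $|e|<|v|^{-k}$, with $R$ large and $k$ depending only on $m$. The change of coordinates and its inverse have derivatives bounded by powers of $|v|$ that depend only on $m$. Hence
$$g_E(v,e)=(v+1,e)+\rho(v,e),\qquad \rho=O(|v|^{-n'}),\qquad\Delta=O(|v|^{-2}),$$
where $n'\to\infty$ with $n$. Consider the equation

(5) $$\beta(u)=-\sum_{j\ge0}\rho\big((u+j,0)+\beta(u+j)\big).$$

For large $n$ and $R$, Cauchy's estimates show that its right side is a contraction of the unit ball of holomorphic maps on $S+R$, with norm $\sup|u|^{k+1}|\beta(u)|$. The solution gives a curve $z(u)$, with $(v,e)=(u,0)+\beta(u)$, such that $g_Ez(u)=z(u+1)$.

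By (4), the orbit $z_j$ satisfies (5) along a real progression $u_0+j$. By uniqueness it lies on this curve.

In both cases, lift the curve by setting
$$t=-\sum_{j\ge0}\Delta\big(E,g_E^jz(u)\big).$$
The series converges and tends to zero at the fixed point. By (3), the lift satisfies the functional equation in (h) or (p), and that equation extends it to all $u\in\mathbb C$.

Any two values of $u$ can be moved by iteration to where the curve is visibly embedded and transverse to $X$: near $u=0$ in case (h), and far along the positive direction in case (p). This proves the assertions about injectivity and immersion.

Under iteration of $DG$, a vector tangent to a $u$-curve tends to zero, while every vector tangent to the hypersurface remains bounded. Since $G$ is symplectic, the two are $\omega$-orthogonal. Thus the $u$-curves are the characteristics. ∎

THEOREM 2. *Fix $p/q$. For all but countably many $E$ at which $p/q$ is broken, there is a holomorphic map $c:\mathbb P^1\to\widehat V\cap\{H=E\}$ that is not everywhere tangent to $X$ and that meets a real orbit through $\Gamma_{p/q}(E)$.*

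*Proof.* Lemma 4 and its time reversal provide countably many analytic families of real stable and unstable curves of $g_E$. At a broken resonance, a compact fundamental piece of one unstable curve lies in a compact piece of one stable curve.

For fixed families and fixed pieces, such a coincidence is expressed by the vanishing of analytic functions of $E$. It therefore holds either at an isolated energy or on a whole interval about it. After discarding countably many energies, we may assume that it persists on an interval.

The two periodic orbits then bound a Lagrangian cylinder for every energy in the interval, so their actions agree. Their periods are the derivatives of the actions with respect to $E$, so these agree too. Thus the same map $G$ serves at both ends.

The stable and unstable hypersurfaces coincide along the cylinders, and hence so do their characteristics. After translating by the real flow, we obtain a stable curve $\psi_+$ and an unstable curve $\psi_-$ that share a real arc.

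Glue their two parameter planes at all points where they define the same germ of a curve in $\widehat V$. The result $\mathcal C$ is Hausdorff by the identity theorem. It is a connected Riemann surface containing a copy of $\mathbb C$, so it is $\mathbb P^1$ or $\mathbb C$. In the first case we are done.

In the second case, $\psi_+$ and $\psi_-$ differ by an affine change of parameter, and $G$ acts on $\mathcal C$ as an affine map. Such a map cannot be both a contraction and an expansion, nor can it be one of these and also a translation. So both ends are of type (p). Parametrizing both curves so that $G$ is $u\mapsto u+1$, we have $\psi_+(u)=\psi_-(u+u_0)$.

This curve has a limit as $u\to\infty$ in $|\arg u|\le2\pi/3$, and also in the opposite sector. The two sectors overlap and cover a neighbourhood of infinity. The singularity at infinity is therefore removable, and again we obtain a map from $\mathbb P^1$. ∎

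## 4. Algebraic separatrices and the theorem of Darboux and Jouanolou

Let $E$ be a regular value of $H$ on $V$, and let $L$ be a component of $\{H=E\}$. It is a smooth affine threefold with an invariant algebraic volume form $\mu$, defined by $dH\wedge\mu=\omega^2$.

THEOREM 3. *Let $c:\mathbb P^1\to\widehat V$ be a nonconstant holomorphic map such that the finite points $\varphi_tc(\zeta)$ lie in $L$. Then these points are not Zariski dense in $L$.*

*Proof.* By Lemma 1, the coordinates $x_j(t,\zeta)$ of $\varphi_tc(\zeta)$ are meromorphic on $\mathbb C\times\mathbb P^1$. They are therefore rational in $\zeta$, with coefficients meromorphic in $t$. Write $x_j=P_j/Q_j$ in lowest terms, with $Q_j$ monic. Let $\mathcal K$ be the field generated over $\mathbb C$ by all the coefficients.

The field $\mathcal K$ is stable under $\partial=d/dt$. Indeed, $\partial x_j$ is a polynomial in the $x_i$, so
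$$Q_j\,\partial P_j-P_j\,\partial Q_j\in\mathcal K[\zeta].$$
Since $\deg\partial Q_j<\deg Q_j$, this linear system over $\mathcal K$ determines $\partial P_j$ and $\partial Q_j$ uniquely.

Suppose that the points are dense. Then $\mathbb C(L)$ embeds in $\mathcal K(\zeta)$, with $X$ corresponding to $\partial$. Pull $\mu$ back to a Kähler differential of $\mathcal K(\zeta)$ over $\mathbb C$, and contract it with $\partial/\partial\zeta$. The result is nonzero, because $\mu$ is a volume form and $c$ is not constant.

In a basis of $\Omega^2_{\mathcal K/\mathbb C}$, this contraction is a vector $a(\zeta)$ with entries in $\mathcal K(\zeta)$. The invariance of $\mu$ gives an equation $\partial a=Ma$, where $M$ is a matrix over $\mathcal K$.

If $a$ has a pole at $\zeta_0\in\overline{\mathcal K}$, then $\partial\zeta_0=0$, for otherwise $\partial a$ would have a pole of higher order. Hence $\zeta_0\in\mathbb C$. But $c(\zeta_0)$ is a solution, and it is finite for all $t$ outside a discrete set. So the $x_j$ have no pole along $\zeta=\zeta_0$, and neither does $a$.

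The same argument applies at infinity, in the coordinate $1/\zeta$. Thus $a(\zeta)\,d\zeta$ is a regular differential on the projective line. It must vanish, which is a contradiction. ∎

We shall use the theorem of Darboux and Jouanolou [10] in the following form [6]. *A vector field on an irreducible complex affine variety that has infinitely many invariant irreducible hypersurfaces has a nonconstant rational first integral.*

THEOREM 4. *There is a $\delta_0>0$ such that every resonance with $|p/q-\alpha|<\delta_0$ is intact at every $E\in\mathcal E$.*

*Proof.* Fix a regular value $E\in\mathcal E$ outside the countably many exceptional sets of Theorem 2. Let $\mathcal T_E$ be the invariant torus through $\Gamma_\alpha(E)$, and let $L$ be the component of the energy level containing it. Let $\iota=0$ be a regular real analytic equation of $\mathcal T_E$ in $L$.

We first make an observation about invariant algebraic surfaces in $L$.

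(∗) *Near $\mathcal T_E$, such a surface is either empty or equal to $\{\iota=0\}$.*

Indeed, remove the local component $\{\iota=0\}$ if it is present. What remains meets $\mathcal T_E$ in a proper closed invariant subset. That subset is empty, because the flow on $\mathcal T_E$ is minimal.

Suppose now that broken resonances at $E$ accumulate at $\alpha$. By Theorems 2 and 3, each of them yields an irreducible invariant algebraic surface that meets $\Gamma_{p/q}(E)$. These graphs tend to $\Gamma_\alpha(E)$, so by (∗) infinitely many of the surfaces are distinct. Hence there is a nonconstant rational first integral $F$ on $L$.

Apply (∗) to the zeros and poles of $F$. Replacing $F$ by $1/F$ if necessary, we find that $F$ is holomorphic near $\mathcal T_E$. It is constant on $\mathcal T_E$. Subtract this constant and apply (∗) again. We get $F=\iota^ju$, with $j\ge1$ and $u$ nowhere zero.

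Then $\iota|u|^{1/j}$ is a real analytic first integral without critical points near $\mathcal T_E$. Its level curves in the section are invariant graphs. Each carries a smooth positive invariant measure, so $\Pi_E$ is conjugate to a rotation on each. For $p/q$ near $\alpha$, a periodic point of $\Gamma_{p/q}(E)$ lies on one of these graphs, which therefore consists of periodic points. The resonance is intact, a contradiction.

Thus each of uncountably many energies has an interval about $\alpha$ free of broken resonances. One interval serves for infinitely many of these energies. By Lemma 3(b), it serves for all of $\mathcal E$. ∎

## 5. The disappearance of small divisors

By Theorem 4 and Lemma 3(a), the real system has the following property near $\mathcal T$.

(P) *Every periodic orbit with rotation number near $\alpha$ lies on a torus of periodic orbits of the same energy and rotation number.*

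This property is preserved by real changes of coordinates close to the identity.

THEOREM 5. *Property* (P) *implies that there is a real analytic first integral $F$ near $\mathcal T$ with $dF\wedge dH\ne0$.*

*Proof.* We shall remove $f$ from (1) by a quadratic iteration, with $E$ as a holomorphic parameter. Put $\nu=h_I$, and consider the domain
$$D(\rho,r):\qquad|\operatorname{Im}\theta|,\ |\operatorname{Im}s|<\rho,\qquad|\nu(I,E)-\alpha|<r,\qquad|E|<r_0.$$
On it, $\nu$ serves as a coordinate in place of $I$, and $|h_{II}|$ lies between fixed positive constants.

Suppose that $|f|\le\epsilon$ on $D(\rho,r)$. Let $\delta<\min(\rho,r)/10$ be small, and suppose that $\epsilon\le\delta^{\kappa}$, where $\kappa$ is a large absolute constant. Put $N=\lceil\delta^{-1}\log(1/\epsilon)\rceil$, and write
$$f=\sum_k f_k(I,E)\,e^{i(k_1\theta+k_2s)},\qquad |k|=|k_1|+|k_2|.$$

*The resonant coefficients.* Let $q\le N$ and $|p/q-\alpha|<r-\delta$. Define $I_{p/q}(E)$ by $\nu=p/q$, and put $\ell=2\pi q$.

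Start an orbit at $(\theta,I)$ at time $s$, where $|\operatorname{Im}\theta|,|\operatorname{Im}s|<\rho-\delta$ and $|I-I_{p/q}|\le C_1\ell\epsilon/\delta$. Follow it to time $s+\ell$. By Cauchy's estimates, the action changes by $O(\ell\epsilon/\delta)$, and the angle changes by $\ell\nu(I,E)+O(\ell^2\epsilon/\delta)$.

For $C_1$ large, Rouché's theorem gives a unique initial action $I=Y(\theta,s,E)$ in this disc for which the angle advances by exactly $2\pi p$. The function $Y$ is holomorphic. The orbit stays within $O(\ell^2\epsilon/\delta)$ of the unperturbed resonant orbit, so its change of action is

(6) $$W=-\int_0^\ell f_\theta\big(\theta+\sigma p/q,\ s+\sigma,\ I_{p/q},\ E\big)\,d\sigma+O(\ell^3\epsilon^2\delta^{-3}).$$

For real $s$ and $E$, the flow preserves $\oint I\,d\theta$. Thus $\int_0^{2\pi}W\,d\theta=0$, and $W$ has a real zero. This zero gives a periodic orbit, so by (P) it is not isolated. It follows that $W$ vanishes for all real arguments, and hence identically.

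Taking Fourier coefficients in (6), we obtain

(7) $$|f_k(I_{p/q},E)|\le CN^2\epsilon^2\delta^{-3}e^{-(\rho-\delta)|k|}\qquad\text{when } k\ne0 \text{ and } k_1p+k_2q=0.$$

*The change of variables.* Let $0<|k|\le N$. If $k_1\ne0$ and $p/q=-k_2/k_1$ satisfies $|p/q-\alpha|<r-\delta$, put $\widehat f_k=f_k(I_{p/q},E)$. Otherwise put $\widehat f_k=0$. Define
$$\chi=\sum_{0<|k|\le N}\frac{f_k-\widehat f_k}{i(k_1\nu+k_2)}\,e^{i(k_1\theta+k_2s)}.$$

In the first case the quotient has a removable singularity. We estimate it by the maximum principle, using that the divisor has modulus at least $\delta$ on $|\nu-\alpha|=r$. In the second case the divisor has modulus at least $\delta$ for $|\nu-\alpha|\le r-2\delta$. Thus $\chi$ is holomorphic on $D(\rho-2\delta,r-2\delta)$, real for real arguments, and bounded by $C\epsilon\delta^{-3}$.

By (7) and the choice of $N$,
$$(\nu\partial_\theta+\partial_s)\chi=f-f_0+O(N^2\epsilon^2\delta^{-5})$$
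on that domain. The symplectic change of variables generated by $\chi$ differs from the identity by $O(\epsilon\delta^{-4})$. It transforms $K$ into $h_++f_+$, where $h_+=h+f_0$ and
$$|f_+|\le CN^2\epsilon^2\delta^{-5}\le\epsilon^{3/2}.$$
This estimate holds on the domain $D(\rho-5\delta,r-5\delta)$ defined by $h_+$. The derivatives of $h$ of order at most two change by $O(\epsilon\delta^{-2})$, and (P) still holds.

*Convergence.* Choose $m_0>\kappa$ in (1). Start with a fixed $\rho$ and with $r=r_0$ small, so that $\epsilon_0\le Cr_0^{m_0}$. Put $\delta_j=2^{-j}r_0/100$ and $\epsilon_{j+1}=\epsilon_j^{3/2}$. Then $\epsilon_j\le\delta_j^{\kappa}$ for all $j$, and the total loss of domain is at most $r_0/10$.

The transformations converge, with their derivatives, to a holomorphic change of variables close to the identity whose image contains $\mathcal T$. In the new variables $K$ depends only on $E$ and the new action. Take $F$ to be the new action, with $H$ substituted for $E$. ∎

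*Proof of the Main Theorem.* By Theorems 4 and 5, there is a second integral near $\mathcal T$. It is constant on $\mathcal T$, by minimality. The theorem of Liouville and Arnold gives analytic action-angle coordinates, which proves (a).

For (b), shrink $D$ so that $\Theta$ is holomorphic for $J\in D$ and $|\operatorname{Im}\vartheta|<\rho$. Put $\Omega=\nabla H_0$. By the twist condition, $\Omega_1/\Omega_2$ is not constant, so it is nonreal on a nonempty open set $D'\subset D$. For $J\in D'$ we have $\mathbb R^2+\mathbb C\,\Omega(J)=\mathbb C^2$. The formula
$$\Theta(\vartheta+t\Omega(J),J)=\varphi_t\Theta(\vartheta,J)$$
therefore extends $\Theta$ to $\mathbb C^2\times D'$. The extension is well defined because the tube $|\operatorname{Im}\vartheta|<\rho$ is convex. Its coordinates are meromorphic by Lemma 1.

Now apply the theorem of Levi and Rothstein to $(t,v,J)\mapsto\Theta(tv,J)$, with parameters $(v,J)\in\mathbb C^2\times D$. This function extends meromorphically to all $t$. It is invariant under $(t,v)\mapsto(\lambda t,v/\lambda)$, so $\{t=1\}$ is not a polar hypersurface. Its restriction to $t=1$ is the required extension. ∎

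*Remark.* Suppose that the solutions of (i) are meromorphic for an open set of initial values in $\mathbb C^6$, which is the hypothesis of [11, §5]. The theorem of Levi and Rothstein then gives (K) on every regular coadjoint orbit, and the Main Theorem applies there for all values of $c_j$, $\mathbf a$ and $k$. The same holds for every real polynomial Hamiltonian on these Lie algebras, including those of a body in an ideal fluid.
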